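\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\scL}{\mathcal{L}}
\newcommand{\scM}{\mathcal{M}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scP}{\mathcal{P}}
\newcommand{\scV}{\mathcal{V}}
\newcommand{\scW}{\mathcal{W}}
\newcommand{\scX}{\mathcal{X}}
\newcommand{\scY}{\mathcal{Y}}
\newcommand{\scZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\DF}{DF}
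\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\val}{val}

\title[K-stable reduction near the canonical class]{K-stable reduction and degenerations of cscK metrics near the canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an arbitrary one-parameter degeneration of smooth minimal models of general type, polarised by a class close to the canonical class. We prove that after a finite base change it has a K-stable limit, and that this is its only K-semistable limit. The limit is a crepant modification of the KSBA limit. Its polarisation solves a discrete form of Donaldson's J-equation, and can be irrational.

We show that this limit governs the constant scalar curvature K\"ahler metrics on the fibres. Along subsequences they converge smoothly on its regular locus, with no loss of volume. For surfaces, we prove that the allowed neighbourhood of the canonical class is uniform over any family of finite type. This gives the valuative criterion of properness for K-stability on an open set of polarisations.
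\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(T,0)$ be a smooth pointed complex algebraic curve with local parameter $t$, which we shrink freely. Let $Y^*\to T\setminus\{0\}$ be a smooth projective family with connected fibres $Y_t$ of dimension $n\geq2$, whose canonical class $K$ is nef and big. We call this a \emph{degeneration of general type}. To a relatively ample $\R$-divisor $L$ on $Y^*$ one associates the J-constant
$$\gamma=\frac{K\cdot L^{n-1}}{L^n}.$$

When $L$ is close to $K$, the theory of Donaldson's J-flow applies to each fibre. Dervan--Keller showed that J-stability with respect to $K$ implies K-stability, and gave numerical criteria for it \cite{DK}. The corresponding analytic criterion \cite{Wei}, combined with the work of Chen--Cheng \cite{CC2}, produces a constant scalar curvature K\"ahler (cscK) metric $\omega_t\in c_1(L)$. A principal reason to look for K-stable polarisations is the hope of forming moduli spaces, and so one wants to know what happens as $t\to0$. Is there a K-stable limit, and does it describe the limit of $\omega_t$? In this paper we answer both questions near the canonical class.

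A \emph{filling} of $(Y^*,L)$ is a flat projective extension $\scY\to T$, with $\scY$ normal and $(\scY,Y_0)$ log canonical, together with a relatively ample $\R$-Cartier divisor $\scL$ such that $\scL|_{Y^*}\sim_\R L$. Equivalently, the family is $\Q$-Gorenstein and $Y_0$ is semi-log canonical. These are the singularities that K-semistability allows \cite{Od1}. Each irreducible component $V_1,\dots,V_r$ of $Y_0$ has its own J-constant $\gamma_i$.

\begin{definition}\label{def:J}
A filling has \emph{constant slope} if $\gamma_i=\gamma$ for all $i$, that is, if
\begin{equation}\label{eq:J}
K\cdot\scL^{n-1}\cdot V_i=\gamma\,\scL^n\cdot V_i\qquad(1\leq i\leq r).
\end{equation}
It is a \emph{J-filling} if, in addition, $K$ is nef and $\frac{n^2}{n^2-1}\gamma\scL-K$ is ample on $Y_0$.
\end{definition}

Our main result is a stable reduction theorem.

\begin{theorem}\label{thm:red}
Let $Y^*$ be a degeneration of general type, and let $H_1,\dots,H_\rho$ be line bundles on $Y^*$. After a finite base change, there is $\eps>0$ such that the following hold for every relatively ample $L=K+\sum h_jH_j$ with $h_j\in\R$ and $|h_j|<\eps$.
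\begin{itemize}
\item[(i)] $(Y^*,L)$ has a J-filling $(\scY,\scL)$. There is a crepant birational morphism from $\scY$ to the KSBA stable family, contracting no component of $Y_0$.
\item[(ii)] $(Y_0,\scL|_{Y_0})$ is K-stable.
\item[(iii)] $(\scY,\scL)$ is the only filling with K-semistable central fibre, and this remains true after any further finite base change.
\end{itemize}
\end{theorem}

Nothing is assumed about the singularities of the KSBA limit, or about how the $H_j$ extend to it. Our second result shows that the cscK metrics select the same limit. Write $V_i^\circ=V_i\setminus\Sing Y_0$.

\begin{theorem}\label{thm:conv}
Let $(\scY,\scL)$ be a J-filling. For small $t\neq0$ there is a unique cscK metric $\omega_t\in c_1(L)$ on $Y_t$. Every sequence $t\to0$ has a subsequence along which $\omega_t$ converges, smoothly on compact subsets of each $V_i^\circ$, to a cscK metric $\omega_i$. This metric extends to a positive current in $c_1(\scL)$ on the normalisation of $V_i$, and
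$$\int_{V_i^\circ}\omega_i^n=\scL^n\cdot V_i.$$
In particular no volume is lost in the limit.
\end{theorem}

For moduli theory one wants $\eps$ to be independent of the degeneration. We prove this for surfaces.

\begin{theorem}\label{thm:surf}
Let $Y\to S$ be a smooth projective family of minimal surfaces of general type over a variety $S$, and let $H_1,\dots,H_\rho$ be line bundles on $Y$. There is a single $\eps>0$ for which Theorem \ref{thm:red} holds for the pullback along every morphism $T\setminus\{0\}\to S$.
\end{theorem}

Taking for $S$ an atlas of a finite type moduli stack of lattice polarised surfaces, one obtains both the existence and the uniqueness parts of the valuative criterion of properness.

Real coefficients cannot be avoided. In Section \ref{sec:ex} we give a pencil of surfaces in $\pr^1\times\pr^2$, with rational $L$ arbitrarily close to $K$, for which the volumes of the pieces $(V_i^\circ,\omega_i)$ are irrational.

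We do not prove Theorem \ref{thm:surf} in higher dimensions. Nor do we claim that the limits form a bounded family, or that the metrics $\omega_i$ are independent of the subsequence.

\subsection{K-moduli and limits of canonical metrics}

The proposal that K-stability should yield moduli of arbitrary polarised varieties is known as the K-moduli conjecture \cite{Od3}. Stable reduction is known when the polarisation is $K$, by the theory of Koll\'ar, Shepherd-Barron and Alexeev \cite{Kol}, and when it is $-K$ \cite{LXZ}. For other polarisations there are results on separatedness. Hattori proved that specially K-stable limits minimise the CM degree \cite{Hat2}, extending work of Wang--Xu \cite{WX}, and Hashizume--Hattori constructed separated moduli spaces of certain Calabi--Yau fibrations \cite{HH}. These results do not produce limits. To our knowledge, Theorem \ref{thm:red} is the first K-stable reduction theorem for varieties of general type with a polarisation not proportional to $K$.

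Degenerations of negative K\"ahler--Einstein metrics were studied by Tian \cite{Tian}, and in general by Song and Song--Sturm--Wang \cite{Song,SSW}. The limits are the metrics of Berman--Guenancia \cite{BG}. For cscK metrics, Biquard--Rollin treat smoothings of orbifold surfaces \cite{BR}, and Zhang--Zhou study non-collapsed sequences of surfaces \cite{ZZ}. The closest result to Theorem \ref{thm:conv} is that of Pan--T\^o--Trusiani \cite{PTT}, who prove convergence when the central fibre is normal and klt, with coercive Mabuchi functional. In our setting the central fibre may be reducible and need not be klt. The adapted measures can then have unbounded mass, and normalised potentials need not be bounded in $L^1$.

\subsection{J-stability and the choice of limit}

Equation \eqref{eq:J} is the J-equation $\chi\wedge\omega^{n-1}=\gamma\omega^n$, integrated over each component. Its necessity for semistability was observed by Li--Wang for curves and by Hattori in general \cite{LW,Hat1}. We solve it by twisting $\scL$ with the components of the central fibre, an idea familiar from compactified Jacobians \cite{Cap} and from the non-Archimedean Monge--Amp\`ere equation \cite{BFJ}. The components need not be $\Q$-Cartier, so the variety $\scY$ changes with the twist. For $n=2$ the ampleness condition in Definition \ref{def:J} involves the class $\frac43\gamma L-K$ of \cite{DK}. The constant for general $n$ appears in work of Fujita \cite{Fuj}.

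For uniqueness we use a maximum principle on the central fibre. It rests on a numerical inequality which is a strict form, near the canonical class, of the minimal slope property of Datar--Mete--Song \cite{DMS}.

Equation \eqref{eq:J} is also the key to the analysis. A potential on $Y_t$ can be shifted by different constants, of size $|\log|t||$, near different components. The equation says that the linear part of the Mabuchi functional does not see these shifts, and this leads to uniform coercivity. We then prove weighted versions of the estimates of Chen--Cheng \cite{CC1}. Here we use auxiliary Monge--Amp\`ere equations as in \cite{CC1,GP}, B{\l}ocki's use of the Alexandrov maximum principle \cite{Blo}, and the idea from \cite{PTT} of avoiding lower bounds on the reference curvature. Logarithmic scales were used for uniform Skoda estimates by Li \cite{Li}.

\subsection{Organisation of the paper}

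Section \ref{sec:var} proves uniform coercivity along a J-filling (Proposition \ref{prop:coer}), and Section \ref{sec:conv} deduces Theorem \ref{thm:conv}. Section \ref{sec:alg} is independent of these, and contains the proofs of Theorems \ref{thm:red} and \ref{thm:surf}.

Given a J-filling, we can and always will rescale $\scL$ so that
\begin{equation}\label{eq:norm}
\scL-K\text{ is relatively ample},\qquad\gamma=1-\delta,\qquad0<\delta<n^{-2}.
\end{equation}

\section{Variational approach to the degeneration}\label{sec:var}

Fix a J-filling, and work over a small disc around $0$. Constants $A,C,c,\alpha>0$ are independent of $t$ and may change from line to line. We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$.

The variety $\scY$ is klt, so $K$ is relatively semiample by the basepoint-free theorem. Generating sections $\sigma_l$ of some $kK_{\scY/T}$ define volume forms $\mu=(\sum|\sigma_l|^2)^{1/k}$ on the $Y_t$. They satisfy $dd^c\log\mu=\chi$, where $\chi\geq0$ is a smooth form on $\scY$ in $c_1(K)$. Let $\eta$ be a K\"ahler form on $\scY$ in $c_1(\scL-K)$, and set $\theta=\chi+\eta$.

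\subsection{A cylindrical metric on the fibres}

Choose a resolution $\scZ\to\scY$, a composition of blow-ups over $\Sing Y_0$, whose central fibre $\sum b_kE_k$ has simple normal crossing support. We arrange that the strict transforms $E_1,\dots,E_r$ of the $V_i$ are pairwise disjoint. The $E_k$ with $k>r$ are exceptional, and their union is the preimage of $\Sing Y_0$. Let $s_k$ be a section defining $E_k$.

For suitable Hermitian metrics with $|s_k|\leq1$, and suitable $m_k>0$, the function
$$\psi=-1+\sum_{k>r}m_k\log|s_k|^2$$
has the property that $\theta+dd^c\psi$ extends to a K\"ahler form $\Theta$ on $\scZ$. For $i\leq r$ put
$$\psi_i=\psi+m_0\sum_{j\leq r,\ j\neq i}\log|s_j|^2,\qquad\theta_i=\theta+dd^c\psi_i,$$
with $m_0>0$ so small that $\theta_i\geq\Theta/2$. We equip $Y_t$ with the Hermitian metric
$$\hat\Theta=\Theta+\sum_kd\log|s_k|^2\wedge d^c\log|s_k|^2$$
and denote its volume form by $dV$. Let $y_i\in Y_t$ be the point given by a fixed local section through $V_i^\circ$.

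\begin{lemma}\label{lem:geom}
The following hold on $Y_t$.
\begin{itemize}
\item[(i)] Every point $y$ is the centre of a holomorphic coordinate ball of radius $4$, on which $\hat\Theta$ is uniformly equivalent to the Euclidean metric and each $\log|s_k|$ has bounded oscillation. We write $\B_y$ for the concentric unit ball.
\item[(ii)] $ce^{A\psi}dV\leq\mu\leq CdV$, \ $\theta^n\leq Ce^{c\psi}dV$, \ and \ $\Theta\geq ce^{A\psi}\hat\Theta$.
\item[(iii)] The set $\{|\psi|\leq R\}$ has volume at most $CR^n$.
\item[(iv)] The distance from $y_i$ to $y$ is at most $C|\psi_i(y)|$, and $|\psi_i|\leq C|\log|t||$.
\end{itemize}
\end{lemma}

\begin{proof}
Cover the central fibre of $\scZ$ by finitely many polydiscs on which $t=\prod z_k^{b_k}$, with $z_k$ an equation for $E_k$. When each such $z_k$ is replaced by $\log z_k$, the metric $\hat\Theta$ is equivalent to the Euclidean one and $Y_t$ is locally an affine hyperplane. This gives (i). At most one of the $z_k$ has $k\leq r$, and on $Y_t$ it is determined by the others. This gives (iii) and the last inequality of (ii).

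The ratio $\mu/dV$ is comparable to $\prod|s_k|^{2a_k}$, where the $a_k$ are the log discrepancies of $(\scY,Y_0)$. These are non-negative, and vanish for $k\leq r$. The ratio $\theta^n/dV$ extends smoothly to $\scZ$, as the determinant of $\theta$ on the relative logarithmic tangent bundle. At a general point of an exceptional $E_k$ this bundle maps to $TE_k$, on which $\theta$ is degenerate. The ratio therefore vanishes on every exceptional divisor, which proves (ii).

The bound on $|\psi_i|$ holds because $\prod|s_k|^{b_k}$ is comparable to $|t|$. The connected manifold $Y_t$ meets each polydisc in boundedly many connected pieces, each of diameter $O(|\log|t||)$. So for the distance bound we may assume that $|\psi_i(y)|$ is a small multiple of $|\log|t||$, and then $y$ is close to $E_i$. Increase the $|z_k|$, $k\neq i$, to a fixed size, keeping $t$ constant. This is a path of length $O(|\psi_i(y)|)$ ending near a fixed compact subset of $V_i^\circ$, and hence at bounded distance from $y_i$.
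\end{proof}

Choose a smooth partition of unity $\rho_1,\dots,\rho_r$ on $\scZ$ with $\rho_i=1$ near $E_i$. Then
\begin{equation}\label{eq:rho}
\psi_i\geq\psi-C\ \text{ on }\Supp\rho_i,\qquad\psi_i\leq c\log|t|\ \text{ on }\Supp\rho_j\quad(j\neq i).
\end{equation}

\subsection{Estimates for K\"ahler potentials}

In this subsection $u$ is any smooth function on $Y_t$ with $\theta_u=\theta+dd^cu\geq0$. We denote by $c_i(u)$ its average over $\B_{y_i}$.

If $\Xi$ is a closed semipositive $(1,1)$-form, then integrating $dd^cu$ against the truncation $\min(\max(u,a),b)-a$ gives
\begin{equation}\label{eq:trunc}
\int_{\{a<u<b\}}du\wedge d^cu\wedge\Xi^{n-1}\leq(b-a)\int_{Y_t}\theta\wedge\Xi^{n-1}.
\end{equation}

\begin{lemma}\label{lem:skoda}
There are $A,\alpha,C>0$ such that for all $u$, $y$ and $0<\alpha'\leq\alpha$,
$$u-c_i(u)\leq-A\psi_i,\qquad\int_{\B_y}e^{\alpha'|u-c_i(u)|}dV\leq Ce^{-\alpha'A\psi_i(y)}.$$
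Moreover $|c_i(u)-c_j(u)|\leq C|\log|t||$ and $\int_{Y_t}\rho_i|u-c_i(u)|\,\theta^n\leq C$.
\end{lemma}

\begin{proof}
For a large fixed $C$, the form
$$\Xi=C\Theta+\sum_kdd^c\log\left(|s_k|^2+|s_k(y)|^2\right)$$
is positive on $Y_t$, has cohomology class independent of $y$, and dominates $c\hat\Theta$ on the coordinate ball at $y$. Let $m$ be a median of $u$ on this ball. Apply the Sobolev--Poincar\'e inequality to $\min((u-m)_\pm,\lambda)$. By \eqref{eq:trunc}, the subset of the ball where $|u-m|>\lambda$ has volume at most $C\lambda^{-n/(n-1)}$. Thus $u-m$ is bounded in $L^1$ on the ball.

Since $dd^cu\geq-C\hat\Theta$, the sub-mean value inequality and Skoda's local integrability theorem give $u\leq m+C$ on $\B_y$ and $\int_{\B_y}e^{\alpha|u-m|}dV\leq C$. The $L^1$ bound also shows that the medians at nearby points differ by a bounded amount. Lemma \ref{lem:geom} (iv) then gives $|m-c_i(u)|\leq C|\psi_i(y)|$. As $\psi_i\leq-1$, this proves the first three claims.

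For the last, cover $\Supp\rho_i\cap Y_t$ by balls $\B_y$ with bounded overlap. By \eqref{eq:rho} and Lemma \ref{lem:geom} (ii), the integral is at most $C\int|\psi|e^{c\psi}dV$. This is bounded by Lemma \ref{lem:geom} (iii).
\end{proof}

The next lemma is where constant slope is used.

\begin{lemma}\label{lem:lin}
Let $\sigma=(\gamma\theta-\chi)\wedge\theta^{n-1}$. Then $|\int_{Y_t}u\,\sigma|\leq C$ for all $u$.
\end{lemma}

\begin{proof}
We have $|\sigma|\leq C\theta^n$ and $\int_{Y_t}\sigma=0$. By Lemma \ref{lem:skoda},
$$\int_{Y_t}u\,\sigma=\sum_i\big(c_i(u)-c_1(u)\big)\int_{Y_t}\rho_i\sigma+O(1).$$
The fibre integral of a smooth form on $\scZ$ is continuous at $t=0$. It has an asymptotic expansion there in powers of $t$, $\bar t$, $|t|$ and $\log|t|$ \cite{Bar}, so it is H\"older continuous at $0$. The form $\sigma$ vanishes on the exceptional divisors, so the integral of $\rho_i\sigma$ over the central fibre is $\int_{E_i}\sigma$. This is zero by \eqref{eq:J}. The sum above is therefore $O(|t|^c|\log|t||)$.
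\end{proof}

\subsection{Uniform coercivity}

For a K\"ahler potential $u$ on $Y_t$ and a closed $(1,1)$-form $\beta$, set
$$E(u)=\frac1{n+1}\sum_{j=0}^n\int u\,\theta_u^j\wedge\theta^{n-j},\qquad E_\beta(u)=\sum_{j=0}^{n-1}\int u\,\beta\wedge\theta_u^j\wedge\theta^{n-1-j}.$$
Aubin's functionals $I(u)=\int u(\theta^n-\theta_u^n)$ and $J(u)=\int u\,\theta^n-E(u)$ satisfy $0\leq J/n\leq I-J\leq nJ$. Writing $\theta_u^n=e^F\mu$, the Mabuchi functional is, up to an additive constant,
$$M(u)=\int F\,\theta_u^n+E_\chi(u)-n\gamma E(u).$$

\begin{proposition}\label{prop:coer}
There are $c,C>0$, independent of $t$, such that
$$M(u)\geq\int F_+\,\theta_u^n+cJ(u)-C,\qquad M(0)\leq C.$$
\end{proposition}

\begin{proof}
We have $E_\theta-nE=I-J$, and integration by parts gives $E_\eta(u)\leq n\int u\,\eta\wedge\theta^{n-1}$. Since $\chi=\theta-\eta$ and $\sigma=(\eta-\delta\theta)\wedge\theta^{n-1}$, Lemma \ref{lem:lin} yields
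\begin{equation}\label{eq:Jcoer}
E_\chi-n\gamma E\geq(I-J)-n\delta J-n\int u\,\sigma\geq\Big(\frac1n-n\delta\Big)J-C.
\end{equation}
The coefficient of $J$ is positive by \eqref{eq:norm}.

It remains to control $F_-$. Let $w=|\psi|^{1/3}$. Then
$$\theta_{-w}=\theta+\tfrac13|\psi|^{-2/3}(\Theta-\theta)+\tfrac29|\psi|^{-5/3}d\psi\wedge d^c\psi>0,$$
and since $\theta\leq C\Theta$,
$$w\,\theta_{-w}^n\leq C\big(w\,\theta^n+\Theta^n+|\psi|^{-4/3}d\psi\wedge d^c\psi\wedge\Theta^{n-1}\big).$$
The right hand side has bounded integral, by Lemma \ref{lem:geom} and by \eqref{eq:trunc} applied to $\psi$ on intervals of length one. Hence $E(-w)\geq-\int w\,\theta_{-w}^n\geq-C$. Concavity of $E$ now gives
$$\int w\,\theta_u^n\leq(I-J)(u)-E(-w)\leq nJ(u)+C.$$
For $\eps>0$ we have pointwise $F_-e^F\leq\eps we^F+e^{-\eps w}$, and $\int e^{-\eps w}\mu\leq C_\eps$ by Lemma \ref{lem:geom}. So $\int F_-\theta_u^n\leq\eps nJ(u)+C_\eps$. With \eqref{eq:Jcoer} and small $\eps$, this is the first claim. Finally $\log(\theta^n/\mu)\leq C|\psi|$, which has bounded integral against $\theta^n$.
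\end{proof}

By the theorem of Chen--Cheng \cite{CC2}, coercivity implies that $Y_t$ carries a cscK metric $\omega=\theta+dd^c\varphi$. It minimises $M$, and it is unique because $Y_t$ has no holomorphic vector fields \cite{BB}. From now on $F$ refers to this metric, and $\Delta=\tr_\omega dd^c$. We have
\begin{equation}\label{eq:csck}
\omega^n=e^F\mu,\qquad\Delta F=n\gamma-\tr_\omega\chi,\qquad\int F_+\,\omega^n+I(\varphi)\leq C.
\end{equation}

\section{Convergence result for the cscK metrics}\label{sec:conv}

We study one component at a time. Fix $i$, and normalise $\varphi$ by $c_i(\varphi)=0$.

\subsection{Estimates for the potential and the volume form}

\begin{lemma}\label{lem:int}
For $0<\eps\leq1$ we have $\int(\eps\psi_i-\varphi)_+\,\omega^n\leq C_\eps$.
\end{lemma}

\begin{proof}
We first show that $|c_j(\varphi)|\leq C|\log|t||^{1/2}$ for all $j$. Suppose that $V_j$ and $V_k$ meet in codimension one. Near a general point of the intersection, $\scY$ is the product of $\{xx'=t^m\}$ with a polydisc. There $Y_t$ is the product of the polydisc with an annulus of modulus $O(|\log|t||)$. The bound
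\begin{equation}\label{eq:dir}
\int d\varphi\wedge d^c\varphi\wedge\theta^{n-1}\leq I(\varphi)\leq C
\end{equation}
controls the Dirichlet integral along the annuli. By Cauchy--Schwarz, the averages of $\varphi$ over the two ends differ by $O(|\log|t||^{1/2})$. By Lemma \ref{lem:skoda} these averages are within $O(1)$ of $c_j(\varphi)$ and $c_k(\varphi)$. The claim follows, as $Y_0$ is Cohen--Macaulay and hence connected in codimension one.

By \eqref{eq:rho} we now have $\eps\psi_i-c_j(\varphi)\leq C_\eps$ on $\Supp\rho_j$, for every $j$. Let $v=\max(\varphi,\eps\psi_i)$, a bounded $\theta$-psh function. The last claim of Lemma \ref{lem:skoda} gives $\int(v-\varphi)\theta^n\leq C_\eps$. Since $v\geq\varphi$,
\[
\frac1{n+1}\int(v-\varphi)\,\omega^n\leq E(v)-E(\varphi)\leq\int(v-\varphi)\,\theta^n+J(\varphi)\leq C_\eps.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:Lq}
For $\lambda\geq4$, $q\geq1$ and $y\in Y_t$,
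$$\|e^{F-\lambda\varphi}\|_{L^q(\B_y,dV)}\leq C_{\lambda,q}\,e^{-3\psi_i(y)}.$$
\end{lemma}

\begin{proof}
Let $G=F-\lambda\varphi+\psi_i$ and $\Phi=\log(1+e^G)$. By \eqref{eq:csck} and Lemma \ref{lem:int}, $\int\Phi\,\omega^n\leq C_\lambda$. By Yau's theorem we can solve
$$\theta_u^n=b\,\Phi\,\omega^n,\qquad c_i(u)=0,$$
with a constant $b\geq c_\lambda>0$. Let $A,\alpha$ be as in Lemma \ref{lem:skoda}, so that $u+A\psi_i\leq0$. Put $\kappa=\min(\alpha/q,1/(A+1))$. Using $\chi\leq\theta$, $dd^c\psi_i\geq-\theta$ and the arithmetic-geometric mean inequality,
$$\Delta\big(G+\kappa(u+A\psi_i)\big)\geq-\lambda n+(\lambda-3)\tr_\omega\theta+\kappa n(b\Phi)^{1/n}.$$
At a maximum point we obtain $G\leq\Phi\leq C$. So $G+\kappa(u+A\psi_i)\leq C$ everywhere, and hence
$$F-\lambda\varphi\leq C-2\psi_i-\kappa u.$$
Lemma \ref{lem:skoda} with $\alpha'=q\kappa$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:C0}
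For $0<\eps\leq1$ we have $\eps\psi_i-C_\eps\leq\varphi\leq-A\psi_i$.
\end{proposition}

\begin{proof}
The upper bound is Lemma \ref{lem:skoda}. Suppose that $\varphi-\eps\psi_i$ attains its minimum $m$ at $y$, and let $z$ be the coordinates on $\B_y$. By Lemma \ref{lem:geom},
$$\theta+\eps dd^c\psi_i\geq\eps\theta_i\geq s\,dd^c|z|^2,\qquad s=c_\eps e^{A\psi_i(y)}\leq1.$$
The function $v=\varphi-\eps\psi_i+s|z|^2$ satisfies $dd^cv\leq\omega$, and $v\geq v(y)+s$ on $\partial\B_y$. Let $P\subset\B_y$ be the set of points where $v$ has a supporting affine function of slope less than $s/2$. The Alexandrov maximum principle gives $cs^{2n}\leq\int_P\det D^2v$.

On $P$ the real Hessian is semipositive, so
$$\det D^2v\leq C\det(v_{j\bar k})^2\leq Ce^{2F}.$$
On $P$ we also have $v\leq m+s$, and so $\varphi\leq m+\eps\psi_i(y)+C$. Lemma \ref{lem:Lq} with $q=2$ gives
$$e^{nA\psi_i(y)}\leq C_{\eps,\lambda}\,e^{\lambda m+(\lambda\eps-3)\psi_i(y)}.$$
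Choosing $\lambda\eps\geq nA+4$, we conclude that $m\geq-C_\eps$.
\end{proof}

\subsection{Second order estimates}

Let $\tau=\tr_\omega\theta_i$.

\begin{proposition}\label{prop:C2}
For all $R$ and $q$, the functions $\tau$ and $\tr_{\theta_i}\omega$ are bounded in $L^q(\{\psi_i\geq-R\},dV)$, uniformly in $t$.
\end{proposition}

\begin{proof}
Fix $\lambda\geq\max(1,2nA)$ and set $f=F+\lambda(\varphi-\psi_i)$. As $\omega=\theta_i+dd^c(\varphi-\psi_i)$,
\begin{equation}\label{eq:f}
\Delta f\leq\lambda(2n-\tau).
\end{equation}
At a minimum point of $f$ we therefore have $\omega\geq\theta_i/2n$, and so $F\geq nA\psi_i-C$ by Lemma \ref{lem:geom}. Proposition \ref{prop:C0} gives $\varphi-\psi_i\geq-\psi_i/2-C$. It follows that $f\geq-C$ on $Y_t$.

The form $\theta_i$ is the restriction of a fixed K\"ahler form on $\scZ$, so its bisectional curvature is bounded above. We also have $\chi\leq C\theta_i$ and
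$$\Ric\omega=-\chi-dd^cf+\lambda\omega-\lambda\theta_i.$$
The Chern--Lu inequality thus gives
$$\Delta\log\tau\geq-C\tau-\tau^{-1}\langle dd^cf,\theta_i\rangle_\omega.$$
Let $\Omega=n(n-1)\theta_i\wedge\omega^{n-2}$. This form is closed, and for any $(1,1)$-form $\beta$,
$$\beta\wedge\Omega=\big(\tau\tr_\omega\beta-\langle\beta,\theta_i\rangle_\omega\big)\omega^n.$$
Put $v=\log\tau-af$, with $a\geq q\geq1$ large. Using \eqref{eq:f},
$$\Delta v\;\omega^n\geq(\tau-C_a)\,\omega^n+\tau^{-1}dd^cf\wedge\Omega.$$

We multiply by $e^{qv}$ and integrate. Since $e^{qv}\tau^{-1}=e^{(q-1)v-af}$, the last term becomes
$$\int e^{qv}\tau^{-1}\big(a\,df-(q-1)dv\big)\wedge d^cf\wedge\Omega\ \geq\ -\frac{(q-1)^2}{4a}\int e^{qv}|dv|^2\,\omega^n,$$
where $|dv|^2=\tr_\omega(dv\wedge d^cv)$. Here we completed the square and used $0\leq dv\wedge d^cv\wedge\Omega\leq\tau|dv|^2\omega^n$. The left hand side becomes $-q\int e^{qv}|dv|^2\omega^n$. Hence
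$$\int e^{qv}(\tau-C_a)\,\omega^n\leq0.$$
On the set $\{\tau\leq C_a+1\}$ the function $v$ is bounded above, because $f\geq-C$. We conclude that $\int\tau^qe^{-qaf}\omega^n\leq C$.

On $\{\psi_i\geq-R\}$ the function $\varphi$ is bounded, $F$ is bounded below, and $\mu$ is comparable to $dV$. By Lemma \ref{lem:Lq}, $e^F$ is bounded there in every $L^q$. Cauchy--Schwarz now bounds $\tau$ in $L^{q/2}$, and $q$ is arbitrary. Finally $\tr_{\theta_i}\omega\leq\tau^{n-1}\omega^n/\theta_i^n$.
\end{proof}

\subsection{Passing to the limit}

We use the following interior estimate of Chen--Cheng \cite[Section 6]{CC1}. Suppose that $\omega$ is a K\"ahler metric with a given constant scalar curvature on the unit ball of $\C^n$, and that $\tr_{\rm euc}\omega$ and $\tr_\omega\omega_{\rm euc}$ are bounded in $L^q$ for some $q>3n(n-1)$. Then on a smaller ball $\omega$ is uniformly equivalent to $\omega_{\rm euc}$, and bounded in every $C^k$ norm.

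\begin{proof}[Proof of Theorem \ref{thm:conv}]
Near each point of $V_i^\circ$ the family is holomorphically trivial and $\psi_i$ is bounded. By Propositions \ref{prop:C0} and \ref{prop:C2} and the interior estimate, a subsequence of the potentials $\varphi-c_i(\varphi)$ converges smoothly on compact subsets of $V_i^\circ$, for each $i$. Denote the limit by $\varphi_i$. Then $\omega_i=\theta+dd^c\varphi_i$ is a cscK metric, and $\varphi_i\geq\eps\psi_i-C_\eps$ for all small $\eps>0$.

The sets $D_R=\{\varphi_i<2\eps\psi_i+R\}$ are therefore relatively compact in $V_i^\circ$, and they exhaust it. By the comparison principle,
$$\int_{D_R}\omega_i^n\geq\int_{D_R}(\theta+2\eps dd^c\psi_i)^n\geq(1-2\eps)^n\int_{D_R}\theta^n.$$
Letting $R\to\infty$ and then $\eps\to0$ gives $\int\omega_i^n\geq\scL^n\cdot V_i$. On the other hand, smooth convergence gives $\sum_i\int\omega_i^n\leq L^n=\sum_i\scL^n\cdot V_i$. So equality holds for each $i$.

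Lastly, consider the normalisation of $V_i$. At a general point of a divisor in the complement of $V_i^\circ$, it is smooth and $\theta$ is K\"ahler. By \eqref{eq:dir}, $\varphi_i$ has finite Dirichlet integral near such a point. Divisors have zero $W^{1,2}$-capacity, so the inequality $\theta+dd^c\varphi_i\geq0$ extends across them. By normality, $\varphi_i$ then extends as a $\theta$-psh function across the remaining set of codimension two.
\end{proof}

\section{Algebro-geometric construction of the limit}\label{sec:alg}

We first recall K-stability in the form we need. Let $(V_i^\nu,\Delta_i)$ be the normalisation of $V_i$ together with its conductor. It is a log canonical pair, with log canonical class the pullback of $K$. A test configuration for $(Y_0,\scL|_{Y_0})$, compactified over $\pr^1$, normalises to a union of test configurations $(\scV_i,\mathcal D_i,\scM)$ for these pairs. Following \cite{Od2,Wang,BHJ}, we set
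$$\DF=\sum_i\Big((K_{\scV_i/\pr^1}+\mathcal D_i)\cdot\scM^n-\frac n{n+1}\gamma\,\scM^{n+1}\cdot\scV_i\Big).$$
We allow $\scM$ to have real coefficients. The central fibre is \emph{K-semistable} if always $\DF\geq0$. It is \emph{K-stable} if moreover $\DF>0$ unless every $\scV_i$ is trivial.

\subsection{J-fillings and K-stability}

The two results of this subsection are known for rational polarisations; see \cite[Theorem 6.6]{Hat1} for the first and \cite{DK,Fuj} for the second. We include the short proofs, which apply to real ones.

\begin{lemma}\label{lem:slope}
A filling with K-semistable central fibre has constant slope.
\end{lemma}

\begin{proof}
Blow up $V_i\times\{0\}$ in $Y_0\times\pr^1$, with exceptional divisor $G$, and take $\scM=\scL-sG$ for small $s>0$. On $\scV_i$ the divisor $G$ is the whole central fibre, so $\scV_i$ contributes $ns(\gamma-\gamma_i)\scL^n\cdot V_i$ to $\DF$. For $j\neq i$, the term linear in $s$ involves only the discrepancies of those exceptional divisors that lie over divisors of $V_j^\nu$. Generically these arise by blowing up the intersection of a reduced boundary component with the central fibre, so their discrepancies vanish. Thus $\gamma_i\leq\gamma$ for all $i$. As $\gamma$ is a weighted average of the $\gamma_i$, equality holds.
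\end{proof}

\begin{proposition}\label{prop:stable}
The central fibre of a J-filling is K-stable.
\end{proposition}

\begin{proof}
We treat each summand of $\DF$ separately. Write $V=V_i^\nu$, let $L$ be its polarisation, and put $N=L-K$. Pass to a resolution dominating both $\scV_i$ and $V\times\pr^1$. Adding a multiple of a fibre to $\scM$ does not change the summand, since $\gamma_i=\gamma$. So we may write $\scM=L-G$, with $G$ exceptional over $V\times\pr^1$. By the negativity lemma $G\geq0$.

Let $e_j=G\cdot\scM^j\cdot L^{n-j}$ and $e=\sum_{j=0}^ne_j$. Then $e_0=0$, and $e_j\leq e_{j+1}$ by the Hodge index theorem, so $e_n\geq e/n$. Also
$$\scM^{n+1}=-e,\qquad L\cdot\scM^n=e_n-e,\qquad N\cdot\scM^n\leq0.$$
The discrepancy term is non-negative because $(V,\Delta_i)$ is log canonical. The summand is therefore at least the J-weight
$$K\cdot\scM^n-\frac n{n+1}\gamma\scM^{n+1}\geq e_n-\frac{1+n\delta}{n+1}\,e\geq\frac{1-n^2\delta}{n(n+1)}\,e.$$
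If $e=0$, then $G$ is exceptional and numerically trivial over $\scV_i$. Hence $G=0$ and $\scV_i$ is trivial.
\end{proof}

Since $e$ is a multiple of the non-Archimedean $J$-norm of \cite{BHJ}, the proof shows that each pair $(V_i^\nu,\Delta_i)$ is uniformly K-stable.

\subsection{Uniqueness of the limit}

\begin{lemma}\label{lem:min}
Let $K,N$ be nef $\R$-divisors on a smooth projective $n$-fold. Suppose that $L=K+N$ is big and that $N\cdot L^{n-1}=\delta L^n$ with $0<\delta<n^{-2}$. Then $K$ is big. If $G\neq0$ is effective and $P=L-G$ is nef and big, then
$$K\cdot P^{n-1}>(1-\delta)P^n.$$
\end{lemma}

\begin{proof}
By Siu's inequality $n\delta L-N$ is pseudoeffective. This class equals $K-(1-n\delta)L$, so $K$ is big.

Subtracting a non-zero effective divisor from a nef and big one strictly decreases the volume \cite[Theorem A]{FKL}. Hence $x=(L^n/P^n)^{1/n}>1$. The Khovanskii--Teissier inequality gives $L\cdot P^{n-1}\geq xP^n$. If $x\geq1+1/n$, then
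$$K\cdot P^{n-1}\geq(1-n\delta)(1+1/n)P^n>(1-\delta)P^n.$$
If $x<1+1/n$, we use instead $N\cdot P^{n-1}\leq N\cdot L^{n-1}$, which gives $K\cdot P^{n-1}\geq(x-\delta x^n)P^n$. In this range $(x^n-1)/(x-1)<2n\leq n^2$, and so $x-\delta x^n>1-\delta$.
\end{proof}

\begin{theorem}\label{thm:uniq}
If $(Y^*,L)$ has a J-filling $(\scY,\scL)$, then every filling $(\scY',\scL')$ of constant slope is isomorphic to it.
\end{theorem}

\begin{proof}
Take a common resolution $p:\scZ\to\scY$, $q:\scZ\to\scY'$, which is an isomorphism over $Y^*$ and whose central fibre has smooth components. Up to $\R$-linear equivalence, $G=p^*\scL-q^*\scL'$ is supported on the central fibre. After adding a multiple of the fibre, $G$ is effective and its support omits some component.

Suppose that $G\neq0$. As $-G$ is $p$-nef, each fibre of $p$ is contained in $\Supp G$ or disjoint from it \cite[Lemma 3.39]{KM}. So $\Supp G=p^{-1}(\Sigma)$ for a non-empty closed subset $\Sigma\subsetneq Y_0$. Since $Y_0$ is connected, some $V_i$ meets $\Sigma$ without being contained in it. On its strict transform $E$, the divisor $G|_E$ is effective and non-zero.

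Now let $Q=q^*K_{\scY'}-p^*K_{\scY}$. Its coefficient along a vertical prime divisor is the log discrepancy for $(\scY,Y_0)$ minus the log discrepancy for $(\scY',Y_0')$. Thus $q_*Q\geq0$. As $-Q$ is $q$-nef, the negativity lemma gives $Q\geq0$. The coefficient of $Q$ along $E$ is non-positive, hence zero. So $Q|_E$ is effective.

By Lemma \ref{lem:min}, $p^*K_\scY|_E$ is big. Therefore $q^*K_{\scY'}|_E$ is big, and $E$ maps birationally to a component of $Y_0'$. Let $P=q^*\scL'|_E$, which is nef and big. Since $\scY'$ has constant slope,
$$\gamma P^n=q^*K_{\scY'}\cdot P^{n-1}\geq p^*K_\scY\cdot P^{n-1}.$$
This contradicts Lemma \ref{lem:min}. So $G=0$. As $\scL$ and $\scL'$ are both relatively ample, $p$ and $q$ contract the same curves, and the fillings are isomorphic.
\end{proof}

\subsection{Existence of the limit}\label{sec:exist}

After a finite base change, $Y^*$ has a semistable model. Its relative canonical model $\scX\to T$ is the KSBA stable family: $\scX$ is canonical, $(\scX,X_0)$ is log canonical, and $K$ is relatively ample \cite{BCHM,Kol}. There is a crepant morphism from $Y^*$ to $\scX\setminus X_0$.

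By \cite[Corollary 1.4.3]{BCHM} there is a crepant $\Q$-factorial model $\scW\to\scX$ that extracts exactly the exceptional divisors of this morphism. Away from the central fibre, $\scW$ and $Y^*$ are isomorphic in codimension one. We write $X_1,\dots,X_r$ for the components of $X_0$ and for their strict transforms. Choose divisors representing the $H_j$, take their closures in $\scW$, and consider the $\R$-divisors
$$B=\sum_jh_jH_j+\sum_ia_iX_i$$
modulo multiples of $X_0$.

The morphism $\scW\to\scX$ is of Fano type, so the following facts hold by \cite[Corollaries 1.1.5 and 1.3.2]{BCHM}. Every $B$ has an ample model $\scY_B\to\scX$. The space of divisors $B$ is a finite union of closed rational polyhedral cones. For each cone there is a birational contraction of $\scW$ over $\scX$ which is a minimal model for all $B$ in that cone, and on which they are semiample over $\scX$.

Each $\scY_B\to\scX$ is crepant, so $(\scY_B,Y_0)$ is log canonical. It has no exceptional divisor over $0\in T$, so it is an isomorphism over the points of codimension at most one in $X_0$. We compute intersection numbers involving $B$ on $\scY_B$. They are continuous in $B$, being polynomial on each cone.

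Let $v_i=K^n\cdot X_i>0$, and put
$$d_i(B)=\frac{K^{n-1}\cdot B\cdot X_i}{v_i},\qquad\bar h=\frac{\sum h_jH_j\cdot K^{n-1}}{K^n},$$
where $\bar h$ is computed on $Y_t$. The $d_i$ can be computed on a general complete intersection surface in $\scX$, so they are linear in $B$. By Zariski's lemma on this surface, for fixed $h$ the map $a\mapsto d$ identifies $\R^r/\R(1,\dots,1)$ with the affine hyperplane
$$\Pi_h=\Big\{d\in\R^r:\ \sum v_i(d_i-\bar h)=0\Big\}.$$
In particular $|B|=\max_{i,j}(|h_j|,|d_i|)$ is a norm.

Each generator of each cone becomes nef over $T$, on the corresponding model, after adding a multiple of $K$. There are finitely many generators, so there is $\Lambda\geq1$ such that
\begin{equation}\label{eq:Lambda}
B+\Lambda|B|K\ \text{ is nef on the central fibre of }\scY_B,\text{ for every }B.
\end{equation}
We enlarge $\Lambda$ so that also $|\bar h|\leq\Lambda|h|$, where $|h|=\max|h_j|$.

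\begin{proposition}\label{prop:exist}
There is $\eps>0$, depending only on $n$ and $\Lambda$, with the following property. If $|h|<\eps$ and $L=K+\sum h_jH_j$ is relatively ample on $Y^*$, then $(\scY_B,K+B)$ is a J-filling for some choice of the $a_i$.
\end{proposition}

\begin{proof}
Apply the Khovanskii--Teissier inequalities to $K$ and the nef class in \eqref{eq:Lambda}. Expanding, we get
$$|B^k\cdot K^{n-k}\cdot X_i|\leq v_i(3\Lambda|B|)^k.$$
For small $\Lambda|B|$, the J-constant of $K+B$ on the $i$th component is therefore
$$\gamma_i=1-d_i+O(\Lambda^2|B|^2),$$
with implied constant depending only on $n$. Consider the continuous map
$$\Psi:d\longmapsto\Big(d_i+\gamma_i-\frac{\sum_kv_k\gamma_k}{\sum_kv_k}\Big)_{i}$$
on the compact convex set $\{d\in\Pi_h:|d_i-\bar h|\leq|h|\text{ for all }i\}$. It takes values in $\Pi_h$. On this set $|B|\leq2\Lambda|h|$, so $\Psi_i=\bar h+O(\Lambda^4|h|^2)$. For small $\eps$ the set is mapped to itself, and Brouwer's theorem gives a fixed point. There the $\gamma_i$ are all equal, and so they equal $\gamma$.

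Since $L$ is relatively ample, $\scY_B$ restricts to $Y^*$. As $B$ is ample over $\scX$, \eqref{eq:Lambda} shows that $B+sK$ is ample on the central fibre for every $s>\Lambda|B|$. For small $\eps$ this applies to $s=1$ and to $s=1-\frac{n^2-1}{n^2\gamma}$, because $\gamma$ is close to $1$. Thus $K+B$ and $\frac{n^2}{n^2-1}\gamma(K+B)-K$ are ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:red}]
Parts (i) and (ii) are Propositions \ref{prop:exist} and \ref{prop:stable}. Log canonicity of $(\scY,Y_0)$ is preserved by finite base change \cite[Chapter 2]{Kol}, so the base change of a J-filling is a J-filling. Part (iii) now follows from Lemma \ref{lem:slope} and Theorem \ref{thm:uniq}.
\end{proof}

\subsection{Uniformity for surfaces}

To prove Theorem \ref{thm:surf} we must bound $\Lambda$ independently of the degeneration. The models $\scY_B$ are not known to be bounded, and the double curves may be smoothed at very different rates. We deal with this by passing to a valuation ring of higher rank.

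\begin{proof}[Proof of Theorem \ref{thm:surf}]
After stratifying $S$, we may assume that the $H_j$ are divisors whose supports contain no fibre. Suppose that no uniform $\Lambda$ exists. Then for each $\nu\in\mathbb N$ there are a degeneration with stable family $\scX_\nu\to T_\nu$, a divisor $B_\nu$ with $|B_\nu|\leq1$, and a curve $Z_\nu$ in the central fibre of $\scY_{B_\nu}$ such that
\begin{equation}\label{eq:bad}
(B_\nu+\nu K)\cdot Z_\nu<0.
\end{equation}
This curve is not contracted in $\scX_\nu$, and we use the same name for its image.

\emph{Step 1: the dual graph.} Along a double curve in $X_i\cap X_k$, the stable family is generically \'etale locally $xx'=t^m$. We call $m$ the \emph{thickness} of the curve. We claim that
\begin{equation}\label{eq:kirch}
|a_i-a_k|\leq Cm,
\end{equation}
with $C$ independent of $\nu$. By boundedness of stable surfaces \cite{Ale,Kol}, a fixed multiple $\ell K$ embeds every $\scX_\nu$ with a fixed Hilbert polynomial. For $i\neq k$ let $q_{ik}=K\cdot X_i\cdot X_k\geq0$. Our double curve contributes at least $1/(\ell m)$ to $q_{ik}$. The numbers $K\cdot H_j\cdot X_i$ are bounded, since the components of $H_j$ have bounded degree. Hence $\sum_kq_{ik}(a_k-a_i)$ is bounded for each $i$. Sum this over the $i$ with $a_i\leq s$. After cancellation only non-negative terms remain, so each of them is bounded. Varying $s$ gives \eqref{eq:kirch}.

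\emph{Step 2: the limit.} Fix a non-principal ultrafilter on $\mathbb N$, to which ``almost all'' refers. Extend the order of vanishing at $0\in T_\nu$ to an algebraic closure of $\C(T_\nu)$, and let $\scO$ be the ultraproduct of the resulting valuation rings. It is a valuation ring with algebraically closed fraction field $\F$, and its valuation $\val$ takes values in the hyperreals ${}^*\R$.

The $\scX_\nu$ define an $\scO$-point of a fixed Hilbert scheme, hence a flat projective scheme $\scX$ over $\scO$. Likewise we get a minimal surface $Y_\F\to\scX_\F$ with divisors $H_j$. The sequences of coefficients and thicknesses give elements $h_j,a_i,m$ of ${}^*\R$. Any finitely presented data over $\scO$ descends to almost all $\nu$, after finite base change.

If almost all $Z_\nu$ are double curves, they define a double curve of the closed fibre of $\scX$, and we let $y$ be a general closed point on it. Otherwise choose points of $Z_\nu$ at which the central fibres are smooth, and let $y$ be their limit.

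Take a connected affine \'etale neighbourhood $(U,y)$ as follows. In the smooth case its closed fibre is irreducible; call it $U_1$. In the nodal case $U$ is \'etale over $\Spec\scO[x,x',z]/(xx'-\varpi)$, with $\val\varpi=m$, and its closed fibre has exactly two components $U_1,U_2$, both containing $y$.

After shrinking $U$, there are rational functions $f_j$ with $H_j+\dv f_j=0$ on $U_\F$. Indeed, by resolution of singularities the data descends to a smooth complex variety dominated by $\Spec\scO$, on which $\varpi$ defines a simple normal crossing divisor. Over this base $U$ is toroidal with vertical boundary, so its local class groups are generated by vertical divisors.

By Zariski's main theorem, $U$ is open in an integral scheme $\scP$ which is finite over $\scX$. It is flat over $\scO$, hence finitely presented.

\emph{Step 3: comparing valuations.} Each component $X_i$ of the closed fibre defines a valuation on the function field of $\scX$, extending $\val$. These have finitely many extensions $w$ to the function field of $\scP$. We write $i(w)$ for the index of the component below $w$, and $w_b$ for the valuation given by $U_b$.

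A convex subgroup $\Gamma\subset{}^*\R$ is stable under multiplication by bounded hyperreals. It determines a prime $\mathfrak p=\{c\in\scO:\val c\notin\Gamma\}$, and a coarsening $w\bmod\Gamma$. The centre $\zeta\in\scP$ of this coarsening lies over a generic point of $\scX_{\mathfrak p}$. We will use the following observation.
\begin{equation}\label{eq:princ}
\text{If }\overline{\{\zeta\}}\supset U_b,\text{ then }w(f)-w_b(f)\in\Gamma\text{ for every rational function }f\neq0.
\end{equation}
Indeed, $f$ is an element of $\F$ times a unit at the generic point of $U_b$, and such a unit is also a unit at $\zeta$.

In the nodal case, first let $\Gamma$ be the convex subgroup generated by $m$. Then $\varpi\notin\mathfrak p$, so $U\otimes\scO/\mathfrak p$ is normal and has only one component through $y$. The coarsenings of $w_1$ and $w_2$ therefore have the same centre. By \eqref{eq:princ}, $w_1(f_j)-w_2(f_j)=O(m)$. Now set
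$$e(w)=a_{i(w)}+\sum_jh_jw(f_j)+\beta\,w(x)+\beta',$$
and choose $\beta,\beta'\in{}^*\R$ so that $e(w_1)=e(w_2)=0$. Since $|w_1(x)-w_2(x)|=m$, \eqref{eq:kirch} shows that $\beta$ is bounded. In the smooth case we omit the term $\beta\,w(x)$, and choose $\beta'$ so that $e(w_1)=0$.

Let $\mathcal G$ be the set of sections $g$ of positive multiples of $\ell K$ on $\scP$ with $g(y)\neq0$. It is closed under products, and $w(g)\geq0$ is defined using a local trivialisation. Fix $w$, and now let $\Gamma$ be the convex subgroup generated by the $w(g)$ with $g\in\mathcal G$. We claim that $e(w)\in\Gamma$.

No $g\in\mathcal G$ vanishes at $\zeta$, so $y\in\overline{\{\zeta\}}$ by ampleness. This closure is flat over $\scO/\mathfrak p$, so its closed fibre has pure dimension two and contains some $U_b$. Thus \eqref{eq:princ} applies. Moreover $X_{i(w)}$ and $X_{i(w_b)}$ lie in the closure of one component of $\scX_{\mathfrak p}$.

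Cut $\scX$ by a hyperplane that is general both on the closed fibre and over $\mathfrak p$. This gives a nodal curve over $\scO$, and by Bertini's theorem its components correspond to those of $\scX$ in both fibres. Its dual graph over $\mathfrak p$ is obtained from that of its closed fibre by contracting the edges whose thickness lies in $\Gamma$. So $X_{i(w)}$ and $X_{i(w_b)}$ are joined by a chain of such double curves. By \eqref{eq:kirch}, $a_{i(w)}-a_{i(w_b)}\in\Gamma$. Altogether $e(w)=e(w)-e(w_b)\in\Gamma$, as claimed.

\emph{Step 4: conclusion.} Taking products, we find a single $g\in\mathcal G$ with $w(g)+e(w)\geq0$ for every $w$. On the normalisation of $Y_\F$ in the function field of $\scP$, the divisors $H_j+\dv f_j$ and $\dv x$ are supported over $\scP\setminus U$. Multiply $g$ by a high power of an element of $\mathcal G$ that vanishes on $\scP\setminus U$. Since $h_j$ and $\beta$ are bounded, we can arrange that
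$$\sum_jh_j(H_j+\dv f_j)+\beta\dv x+\dv g\geq0$$
on this surface. Say that $g$ is a section of $kK$.

We now descend to almost all $\nu$. On the normalisation of $\scY_{B_\nu}$ in the function field of $\scP_\nu$, consider the $\R$-Cartier divisor
$$B_\nu+\sum_jh_{j,\nu}\dv f_{j,\nu}+\beta_\nu\dv x_\nu+\beta'_\nu\dv t+\dv g_\nu.$$
It is $\R$-linearly equivalent to the pullback of $B_\nu+kK$. Its horizontal coefficients are non-negative. So are its vertical ones, since any sequence of vertical prime divisors has one of the valuations $w$ as its limit. By construction, its support does not contain the curve over $Z_\nu$ that passes through $y_\nu\in U_\nu$. Hence $(B_\nu+kK)\cdot Z_\nu\geq0$ for almost all $\nu$. This contradicts \eqref{eq:bad} once $\nu\geq k$.

So $\Lambda$ is bounded, and Proposition \ref{prop:exist} gives a uniform $\eps$.
\end{proof}

\subsection{An irrational limit}\label{sec:ex}

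Let $\scX=\{F_1F_2=tF_3\}\subset\pr^1\times\pr^2\times\mathbb A^1$, where the $F_j$ are general forms of bidegrees $(0,1)$, $(3,3)$ and $(3,4)$. The general fibre has ample canonical class $K=\scO(1,1)$. For $L=\scO(1+h,1)$ one finds
$$\gamma=\frac{11+4h}{11+8h}.$$
Near the central fibre, the only singularities of $\scX$ are $21$ nodes. Blowing up $\{F_2=t=0\}$ gives a small resolution $\scY$ with central fibre $V_1\cup V_2$. Here $V_1\cong\pr^1\times\pr^1$ is ample over $\scX$, and has normal bundle $\scO(-3,-3)$.

The class $\scL=L+aV_1$ restricts to $\scO(s+h,s)$ on $V_1$, where $s=1-3a$. Equation \eqref{eq:J} reads $2s+h=2\gamma s(s+h)$, and has the solution
$$s=\frac{1-\gamma h+\sqrt{1+\gamma^2h^2}}{2\gamma},\qquad a=\frac h{22}+O(h^2).$$
For small $h>0$ this is a J-filling. By Theorem \ref{thm:conv},
$$\int_{V_1^\circ}\omega_1^2=\frac{1+\sqrt{1+\gamma^2h^2}}{\gamma^2}.$$
Take $h=1/k$ for a large integer $k$, and put $m=k(11k+8)$. Then $m^2(1+\gamma^2h^2)=m^2+11m+16$, which lies strictly between $(m+5)^2$ and $(m+6)^2$. So the volume is irrational. By Theorem \ref{thm:uniq}, no base change of this family has a rationally polarised filling with K-semistable central fibre.

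\medskip

The proof of Theorem \ref{thm:surf} uses that a curve has codimension one in the fibre, so that the stable family is at worst nodal at its generic point. We expect this restriction to be unnecessary.

\begin{conjecture}
Theorem \ref{thm:surf} holds for families of smooth minimal models of general type of any dimension.
\end{conjecture}

\end{document}
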